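# The return times theorem holds for all p, q > 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bourgain's return times theorem, and the associated maximal inequality, for $f\in L^p$ and $g\in L^q$ with arbitrary $p,q>1$. The best previous range was $1/p+1/q<3/2$. Convergence holds even for $f\in L(\log L)^{2+\varepsilon}$ and $g\in L(\log L)^{4+\varepsilon}$. We also show that the theorem fails for $p=1$ and every $q<\infty$.

## 1. Introduction

A *system* is an invertible measure-preserving transformation of a Lebesgue probability space. Given systems $(X,\mu,\tau)$ and $(Y,\nu,\sigma)$, put
$$A_N(f,g)(x,y)=\frac1N\sum_{n=1}^Nf(\tau^nx)g(\sigma^ny),\qquad A^*(f,g)=\sup_N A_N(|f|,|g|).$$
We say that the return times theorem holds for $(p,q)$ if, for every system $X$ and every $f\in L^p(X)$, there is a set $X_0\subset X$ of full measure with the following property. For every $x\in X_0$, every system $Y$ and every $g\in L^q(Y)$, the averages $A_N(f,g)(x,y)$ converge for almost every $y$.

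### Previous results

* Bourgain [3, 4] proved the theorem for $(\infty,\infty)$. Hölder's inequality extends it to $1/p+1/q\le1$.
* Demeter, Lacey, Tao and Thiele [8] proved it for $p>1$, $q\ge2$.
* Demeter [7] proved it, together with the maximal inequality, for $p,q>1$ with $1/p+1/q<3/2$. To my knowledge this is the best range previously known for general systems.
* Assani proved it for all $p,q>1$ when the weights $f\circ\tau^n$ are independent; see [8, Theorem 1.5].
* Assani, Buczolich and Mauldin [1] showed that it fails for $(1,1)$.

See [2] for a survey.

### New results

**Theorem A.** *Let $\varepsilon>0$ and $f\in L(\log L)^{2+\varepsilon}(X)$. There is a set $X_0$ of full measure such that, for every $x\in X_0$, every system $Y$ and every $g\in L(\log L)^{4+\varepsilon}(Y)$, the averages $A_N(f,g)(x,y)$ converge for almost every $y$. In particular, the return times theorem holds for all $1<p,q\le\infty$.*

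**Theorem B.** *Let $1<p,q\le\infty$ and $f\in L^p(X)$. There is a function $C_f$ on $X$ with $\|C_f\|_p\lesssim_{p,q}\|f\|_p$ such that, whenever $C_f(x)<\infty$, for every system $Y$ and every $g\in L^q(Y)$,*
$$\|A^*(f,g)(x,\cdot)\|_{L^q(Y)}\le C_f(x)\|g\|_{L^q(Y)}.$$

**Theorem C.** *Let $X=Y$ be the dyadic odometer. There is a nonnegative $f\in L^1(X)$ such that, for almost every $x$, some nonnegative $g\in\bigcap_{q<\infty}L^q(Y)$ satisfies $\limsup_NA_N(f,g)(x,y)=\infty$ for almost every $y$.*

Thus, for $1<q<\infty$, the return times theorem holds if and only if $p>1$. The only pairs of exponents left undecided are $(p,1)$ with $1<p<\infty$. There Theorem A misses by a power of a logarithm.

### Method

As noted in [7], the wave packet model sums are unbounded beyond the threshold $3/2$, so we do not use them. We expand a high moment of the adjoint of the linearized maximal operator. The expansion shows that it suffices to test the operator, in $L^1$, on products of translates of the weight itself. For a fixed test function, the required estimate fails only on an exponentially small set of $x$. A regularity lemma and an equidistribution lemma then reduce the number of scales enough for a union bound.

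Several ingredients have classical antecedents.

* Testing the weight against its own translates is the self-sampling idea of [4].
* Moment bounds for adjoints are familiar from Córdoba and Fefferman [6].
* The approximation algorithm in Section 5 is a multiscale form of the boosting argument of Trevisan, Tulsiani and Vadhan [10].
* Estimating an operator norm pointwise outside an exceptional set follows [7, 8].
* Grouping scales according to separation of frequencies goes back to Bourgain; see [9].

Apart from Bourgain's theorem for $(\infty,\infty)$, we use only textbook results: the Hardy–Littlewood, Doob and ergodic maximal inequalities, Marcinkiewicz interpolation, the one-third trick and Calderón's transference principle [5].

**Notation.** Implicit constants are absolute unless indicated. We write $e(t)=e^{2\pi it}$, $m'=m/(m-1)$, $\mathbb E_I\phi=|I|^{-1}\int_I\phi$ and $b_z(y)=b(y+z)$. The torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ carries the sup metric. The uncentered Hardy–Littlewood maximal operator is $M_{\rm HL}$.

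## 2. The dyadic statements

Let $W\subset\mathbb R$ be a half-open interval whose length is a power of $2$. Let $\mathcal D$ consist of $W$ and its dyadic descendants down to some fixed generation. No constant will depend on $W$ or on the number of generations.

A *family* is a collection $Q=(Q_I)_{I\in\mathcal D}$ of measurable functions $Q_I:\mathbb R\to[-1,1]$. For $x\in J\in\mathcal D$ and real $b$, define
$$Q_I[b](z)=\mathbb E_I(Q_Ib_z),\qquad M_{J,x}b(z)=\max_{I\in\mathcal D:\ x\in I\subset J}|Q_I[b](z)|.$$
Then $M_{J,x}b(z)\le M_{\rm HL}b(x+z)$. If $b$ is supported in $J$, then $M_{J,x}b$ is supported in $[-|J|,|J|]$.

Let $\|Q\|_{x,m}$ be the least constant such that
$$\int_EM_{W,x}g\le\|Q\|_{x,m}\,|E|^{1/m}\|g\|_{m'}$$
for all real $g\in L^{m'}(\mathbb R)$ and all sets $E$ of finite measure. A single function $f$ is identified with the constant family $Q_I=f$.

**Theorem 2.1.** *Let $f:\mathbb R\to[0,1]$ be measurable and supported in $W$, and let $0<\lambda\le1/2$. For all $x\in W$ outside a set of measure $O(\|f\|_1/\lambda)$, and all even $m\ge2$,*
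$$\|f\|_{x,m}\lesssim m^4\lambda\log^2(1/\lambda).$$

We will decompose $f$ into families with the following two properties.

**Testing.** A family satisfies $T(\alpha,\eta)$ if, for all $J'\subset J$ in $\mathcal D$ and all real $b$ with $|b|\le1_J$,
$$\frac1{|J'|}\int_{J'}\|M_{J',x}b\|_1\,dx\le\alpha\|b\|_1+\eta|J|.\tag{2.1}$$
Here $b$ does not depend on $x$. In particular, (2.1) implies
$$\|Q_{J'}[b]\|_1\le\alpha\|b\|_1+\eta|J|.\tag{2.2}$$

**Complexity.** A function is *$K$-structured* if it has the form $y\mapsto\Psi(y\gamma)$, where $\gamma\in\mathbb R^d$, $1\le d\le K$, and $\Psi:\mathbb T^d\to[-1,1]$ is $K$-Lipschitz. Call $I$ a *change interval* if $I=W$ or if $Q_I$ differs from the function attached to the parent of $I$. A family has *complexity at most $K$* if each $Q_I$ is $K$-structured and each point lies in at most $K$ change intervals.

**Proposition 2.2.** *There is an absolute constant $K_*$ with the following property. Let $m\ge2$ be even, let $K\ge\max(K_*,m^2)$ be a power of $2$, and let $\alpha\ge0$ and $\eta\ge1/K$. Suppose that $Q$ has complexity at most $K$ and satisfies $T(\alpha,\eta)$. Suppose also that either $\alpha=0$ or all $Q_I$ are nonnegative. Put $\Omega=\bigcup\{I:Q_I\not\equiv0\}$. Then, for $x\in W$ outside a set of measure at most $|\Omega|/K$,*
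$$\|Q\|_{x,m}\lesssim m^2\alpha\log K+m(\eta\log K)^{1/m}.$$

## 3. Two lemmas

The first lemma is the John–Nirenberg argument for Carleson sequences.

**Lemma 3.1.** *Suppose $Q$ satisfies $T(\alpha,\eta)$ with $\eta>0$. If $J\in\mathcal D$, $|b|\le1_J$ and $s>0$, then*
$$\big|\{x\in J:\|M_{J,x}b\|_1>s(\alpha\|b\|_1+\eta|J|)\}\big|\le2e^{-s/2}|J|.$$

*Proof.* Put $c=\alpha\|b\|_1+\eta|J|$. For $I\subset J$ define
$$a_I=\int\Big(\max_{I\subset I'\subset J}|Q_{I'}[b](z)|-\max_{I\subsetneq I'\subset J}|Q_{I'}[b](z)|\Big)dz\ge0,$$
where an empty maximum is $0$. By telescoping,
$$V(x):=\|M_{J,x}b\|_1=\sum_{x\in I\subset J}a_I,\qquad\sum_{x\in I\subset J'}a_I\le\|M_{J',x}b\|_1\quad(x\in J'\subset J).$$
Hence (2.1) gives $\sum_{I\subset J'}a_I|I|\le c|J'|$ for all $J'\subset J$. Applying this $n$ times,
$$\int_JV^n\le n!\sum_{J\supset I_1\supset\dots\supset I_n}a_{I_1}\cdots a_{I_n}|I_n|\le n!\,c^n|J|.$$
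So $\int_Je^{V/(2c)}\le2|J|$, and Chebyshev's inequality finishes the proof. ∎

The second lemma says that the distribution of a linear flow on a torus changes at only polynomially many scales, even at exponentially fine accuracy.

**Lemma 3.2.** *Let $K\ge2$ be an integer and let $\gamma\in\mathbb R^d$ with $d\le K^2$. There is a set $\mathcal E(\gamma)\subset\mathbb Z$ with $O(K^5)$ elements and the following property. Suppose $k<l$ and none of $k,\dots,l-1$ lies in $\mathcal E(\gamma)$. Then, for every $K^2$-Lipschitz $\Psi:\mathbb T^d\to[-2,2]$, there is $a\in\mathbb R$ such that*
$$\int_B\Psi(t\gamma)\,dt=a|B|+O(2^{-K}2^j)$$
*for both $j\in\{k,l\}$ and every interval $B\subset[-2^j,2^j]$.*

*Proof.* Put $D=8^K$, $\mathcal B=[-D,D]^d\cap\mathbb Z^d$ and $\rho=2^{-K}/\#\mathcal B$. Define
$$\mathcal E(\gamma)=\{j\in\mathbb Z:\ \rho\le2^j|n\cdot\gamma|\le1/\rho\text{ for some }n\in\mathcal B\}.$$

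We first count this set. Choose $n_1,\dots,n_d\in\mathcal B$ successively, with $n_i$ minimizing $|n\cdot\gamma|$ among the $n\in\mathcal B$ outside the real span of $n_1,\dots,n_{i-1}$. The numbers $\omega_i=|n_i\cdot\gamma|$ are nondecreasing.

Given $0\ne n\in\mathcal B$, let $i$ be least with $n\in\operatorname{span}(n_1,\dots,n_i)$. Then $|n\cdot\gamma|\ge\omega_i$. Cramer's rule, applied to a nonsingular $i\times i$ integer minor, shows that the coefficients of $n$ with respect to $n_1,\dots,n_i$ are at most $d!D^d$ in modulus. Thus
$$\omega_i\le|n\cdot\gamma|\le H\omega_i,\qquad H=d\cdot d!\,D^d.$$
Consequently $\#\mathcal E(\gamma)\le d\,(1+\log_2(H/\rho^2))\lesssim d^2K\le K^5$.

Now replace $\Psi$ by its Fejér mean of degree $D$ in each variable. The uniform error is $O(K^2dD^{-1/2})=O(2^{-K})$. The Fejér mean has the form $\sum_{n\in\mathcal B}c_ne(n\cdot\theta)$ with $|c_n|\le2$.

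For $n\in\mathcal B$, the numbers $2^j|n\cdot\gamma|$ with $k\le j<l$ avoid $[\rho,1/\rho]$ and cannot jump over it. So either $2^l|n\cdot\gamma|<2\rho$ or $2^k|n\cdot\gamma|>1/\rho$. For $j$ and $B$ as in the statement, $\int_Be(t\,n\cdot\gamma)\,dt$ equals $|B|+O(\rho2^j)$ in the first case and $O(\rho2^j)$ in the second. Let $a$ be the sum of the $c_n$ over the first case. It is real by symmetry. Summing over $n$ proves the lemma. ∎

## 4. Proof of Proposition 2.2

Put $s=20m\log K$. The Hardy–Littlewood inequality gives $\|Q\|_{x,m}\lesssim m$ for every $x$. We may therefore assume that $2s\alpha\le1$. Taking $K_*$ large, we also have $3m\le K$.

### Step 1. Marked intervals

For each change interval $J$, fix a frequency vector for $Q_J$. For $I\in\mathcal D$, let $\gamma_I$ be the concatenation of these vectors over the change intervals $J\supset I$. Its dimension is at most $K^2$. Every $Q_J(y)$ with $J\supset I$ is a $K$-Lipschitz function of $y\gamma_I$.

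Call $I$ *marked* if it is a change interval or if $\log_2|I|\in\mathcal E(\gamma_I)$. Along the intervals containing a given point, $\gamma_I$ takes at most $K$ values. So, for $K_*$ large, each point lies in at most $K^7$ marked intervals.

Let $I^*$ be the smallest marked interval containing $I$. Then $Q_I=Q_{I^*}$ and $\gamma_I=\gamma_{I^*}$. If $I\ne I^*$, Lemma 3.2 applies to $\gamma_I$ with $2^k=|I|$ and $2^l=|I^*|$.

### Step 2. The exceptional set

For $x\in J\in\mathcal D$ and measurable $b:\mathbb R\to[-1,1]$, put
$$\Delta_{J,x}(b)=\sup_{B\subset J}\frac{\|M_{J,x}(b1_B)\|_1-s\alpha\|b1_B\|_1}{|J|}.$$
The supremum is over all subintervals $B$, dyadic or not, including the empty one. We have
$$0\le\Delta_{J,x}(b)\le2,\qquad|\Delta_{J,x}(b)-\Delta_{J,x}(\tilde b)|\le3\|b-\tilde b\|_\infty.\tag{4.1}$$

If $B'\subset J$ is an interval of length at most $|J|/K$, then
$$\|M_{J,x}(b1_{B'})\|_1\le\int_{|z|\le|J|}M_{\rm HL}1_{B'}(x+z)\,dz\lesssim|J|\frac{\log K}K\le s\eta|J|.$$
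Divide $J$ into $K$ equal parts. By the last estimate, restricting $B$ to unions of consecutive parts changes $\Delta_{J,x}(b)$ by $O(s\eta)$. There are at most $K^2$ such $B$, and we apply Lemma 3.1 to each $b1_B$. For a suitable absolute constant $C_1$, it follows that
$$\beta_{J,x}(b):=(\Delta_{J,x}(b)-C_1s\eta)_+$$
satisfies, for each fixed $b$,
$$\int_J\beta_{J,x}(b)\,dx\le4K^{2-10m}|J|.\tag{4.2}$$

A *chain* is a tuple $\mathbf J=(J_1\subset\dots\subset J_r)$ of marked intervals, with $1\le r<m$ and repetitions allowed. For $t=(t_2,\dots,t_r)$ define
$$b^{\mathbf J,t}(y)=Q_{J_1}(y)\prod_{i=2}^rQ_{J_i}(y+t_2+\dots+t_i).$$
For $x\in J_1$, let $\Phi_{\mathbf J}(x)$ be the average of $\beta_{J_1,x}(b^{\mathbf J,t})$ over the box $|t_i|\le|J_i|$, $2\le i\le r$. When $r=1$ there is no averaging. Put $\Phi_{\mathbf J}=0$ off $J_1$, and let $\Phi=\sum_{\mathbf J}\Phi_{\mathbf J}$.

Only chains with $J_1\subset\Omega$ contribute to $\Phi$. Each point lies in $J_1$ for at most $K^{7m}$ chains. So (4.2) gives
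$$\int\Phi\le4K^{2-3m}|\Omega|\le K^{-2}|\Omega|.$$
The exceptional set is $\{\Phi>1/K\}$, and its measure is at most $|\Omega|/K$. **From now on, fix $x\in W$ with $\Phi(x)\le1/K$.**

### Step 3. From marked intervals to all intervals

Let $x\in I\in\mathcal D$. Let $b(y)=\Psi(y\gamma_I)$, where $\Psi$ is $mK$-Lipschitz with values in $[-1,1]$. We claim that, for every interval $B\subset I$,
$$\|M_{I,x}(b1_B)\|_1\le2s\alpha\|b1_B\|_1+|I|\big(\beta_{I^*,x}(b)+Cs\eta\big).\tag{4.3}$$

If $I=I^*$, this follows from the definitions. Suppose $I\ne I^*$. Define $M'$ in the same way as $M_{I,x}$, but using only intervals of length at most $|I|/K$. If there are none, put $M'=0$. At most $\log_2K\le s$ intervals have been omitted, and (2.2) applies to each. Hence
$$\|M_{I,x}(b1_B)\|_1\le s\alpha\|b1_B\|_1+s\eta|I|+\|M'(b1_B)\|_1.\tag{4.4}$$

For any bounded interval $B'$, we have $M'(b1_{B'})(z)=1_{B'}(x+z)M'b(z)$ unless $x+z$ is within $|I|/K$ of an endpoint of $B'$. Therefore
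$$\|M'(b1_{B'})\|_1-s\alpha\|b1_{B'}\|_1=\int_{B'-x}\Xi(z)\,dz+O(|I|/K),\tag{4.5}$$
where $\Xi(z)=M'b(z)-s\alpha|b(x+z)|$.

Since $b(y+z)=\Psi(y\gamma_I+z\gamma_I)$, the function $\Xi$ is a $K^2$-Lipschitz function of $z\gamma_I$ with values in $[-1,1]$. This uses nothing about the functions $Q_{I'}$ at smaller scales except the bound $|Q_{I'}|\le1$. Let $a$ be the number that Lemma 3.2 assigns to $\Xi$ and the two scales $|I|$, $|I^*|$.

Take $B'=I^*$ in (4.5). Since $M'\le M_{I^*,x}$, we obtain $a\le\Delta_{I^*,x}(b)+O(1/K)$. Now take $B'=B$. This gives
$$\|M'(b1_B)\|_1-s\alpha\|b1_B\|_1=a|B|+O(|I|/K)\le|I|\big(\Delta_{I^*,x}(b)+C/K\big).$$
Together with (4.4), this proves (4.3).

### Step 4. The moment expansion

Let $I_k$ be the interval of $\mathcal D$ of length $2^k$ containing $x$, and put $w_k=2^{-k}Q_{I_k}1_{I_k}$. Given $g$ and $E$, choose a measurable partition $E=\bigsqcup_kE_k$ and real functions $v_k$ with $|v_k|=1_{E_k}$ such that
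$$\int_EM_{W,x}g=\sum_k\int v_k\,Q_{I_k}[g]=\int gS,\qquad S=\sum_kv_k*w_k.$$
By Hölder's inequality it suffices to estimate $\|S\|_m$. Define
$$T_r=\sum_{k_1\le\dots\le k_r}\int_{E_{k_1}\times\dots\times E_{k_r}}\Big|\int\prod_{i=1}^rw_{k_i}(u-z_i)\,du\Big|\,dz_1\cdots dz_r.$$
Since $m$ is even, $\|S\|_m^m=\int S^m\le m!\,T_m$. We claim that
$$T_{r+1}\le2s\alpha\,T_r+C2^rs\eta|E|\qquad(1\le r<m).\tag{4.6}$$

Label the variables in $T_{r+1}$ as $k_0\le\dots\le k_r$ and $z_0,\dots,z_r$. Fix those with index at least $1$. Put
$$t_i=z_{i-1}-z_i\quad(2\le i\le r),\qquad\mathbf J=(I_{k_1}^*,\dots,I_{k_r}^*),\qquad b=b^{\mathbf J,t}.$$
Then
$$\prod_{i=1}^rw_{k_i}(u-z_i)=2^{-k_1-\dots-k_r}(b1_B)(u-z_1),\qquad B=\bigcap_{i=1}^r(I_{k_i}+z_i-z_1).\tag{4.7}$$
The set $B$ is a subinterval of $I_{k_1}$. Since $I_{k_{i-1}}\subset I_{k_i}$, it is empty unless $|t_i|\le2^{k_i}$ for all $2\le i\le r$.

The sets $E_{k_0}$ are disjoint, so
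$$\sum_{k_0\le k_1}\int_{E_{k_0}}\Big|\int w_{k_0}(u-z_0)(b1_B)(u-z_1)\,du\Big|\,dz_0\le\|M_{I_{k_1},x}(b1_B)\|_1.$$
The function $b(y)$ is an $mK$-Lipschitz function of $y\gamma_{I_{k_1}}$, so (4.3) applies whenever $B\ne\emptyset$.

The first term of (4.3) contributes $2s\alpha T_r$ to our bound for $T_{r+1}$. Indeed, either it vanishes because $\alpha=0$, or $b\ge0$ and $\|b1_B\|_1=|\int b1_B|$. The remaining terms contribute at most
$$\sum_{k_1\le\dots\le k_r}\int\prod_{i=1}^r1_{E_{k_i}}(z_i)\prod_{i=2}^r\frac{1_{|t_i|\le2^{k_i}}}{2^{k_i}}\,\big(\beta_{J_1,x}(b^{\mathbf J,t})+Cs\eta\big)\,dz_1\cdots dz_r.\tag{4.8}$$

*The constant term in (4.8).* Use $\sum_{k_1}1_{E_{k_1}}(z_1)\le1$ and integrate in $z_1$, which produces a factor $2$. Repeat this with $z_2,\dots,z_{r-1}$. Finish with $\sum_{k_r}|E_{k_r}|=|E|$. (When $r=1$, only this last step is needed.) The result is at most $C2^{r-1}s\eta|E|$.

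*The $\beta$ term in (4.8).* Fix a chain $\mathbf J$ with $x\in J_1$. Sum over all $k_i$ with $I_{k_i}^*=J_i$, dropping the ordering constraint.

The variable $t_i$ occurs only in the factors $Q_{J_j}$ with $j\ge i$. By (4.1), $\beta_{J_1,x}(b^{\mathbf J,t})$ is therefore a $3mK$-Lipschitz function of $t_i\gamma_{J_i}$ with values in $[0,2]$, when the other variables are fixed. This remains true after averaging in some of the other variables. By Lemma 3.2, the average over $|t_i|\le2^{k_i}$ differs from the average over $|t_i|\le|J_i|$ by $O(2^{-K})$.

Now sum in $k_1$ using disjointness, and integrate in $z_1$, which occurs only through $t_2$. We get twice the average over $|t_2|\le2^{k_2}$. Replace this by the average over $|t_2|\le|J_2|$, at a cost of $O(2^{-K})$. The result does not depend on $k_2$. We can therefore sum in $k_2$ using disjointness, and integrate in $z_2$, which now occurs only through $t_3$. Continuing in this way, and finishing as before with $\sum_{k_r}|E_{k_r}|\le|E|$, we find that $\mathbf J$ contributes at most
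$$2^{r-1}|E|\big(\Phi_{\mathbf J}(x)+Cr2^{-K}\big).$$
Summing over the at most $K^{7m}$ chains gives
$$2^{r-1}|E|\big(\Phi(x)+CmK^{7m}2^{-K}\big)\lesssim2^r|E|/K,$$
because $m\le\sqrt K$. Since $1/K\le\eta$, this proves (4.6).

### Step 5. Conclusion

If the $Q_I$ are nonnegative, then (2.2) with $J'=J=I_k$ and $b=1_{I_k}$ gives $\|w_k\|_1\le\alpha+\eta$. Hence $T_1\le(\alpha+\eta)|E|$. Iterating (4.6) and using $2s\alpha\le1$, we obtain
$$T_m\lesssim\big((2s\alpha)^m+2^ms\eta\big)|E|.$$
If $\alpha=0$, the same bound is (4.6) with $r=m-1$. In both cases
$$\|S\|_m\le(m!\,T_m)^{1/m}\lesssim m\big(s\alpha+(s\eta)^{1/m}\big)|E|^{1/m}.$$
Since $s=20m\log K$, Proposition 2.2 follows. ∎

## 5. Structured approximation and proof of Theorem 2.1

Let $f$ be as in Theorem 2.1, and let $\delta\le1/8$ be a negative power of $2$. A *basic function* is the truncation to $[-1,1]$ of a function
$$\operatorname{Re}\sum_jc_je(\xi_jy),$$
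where the sum has at most $8\delta^{-8}$ terms, $|c_j|\le1$ and $\xi_j\in\mathbb R$.

We construct functions $P_I:\mathbb R\to[0,1]$ from the top down. At $I$, start with $P$ equal to the function of the parent of $I$, or with $P=0$ if $I=W$. As long as some basic $\phi$ satisfies $\mathbb E_I((f-P)\phi)>\delta$, replace $P$ by the truncation of $P+\delta\phi$ to $[0,1]$.

Since $0\le f\le1$, truncation does not increase $|f-P|$. So each update decreases $\int_I(f-P)^2$ by at least $\delta^2|I|$, and the process stops. Call the result $P_I$, and let $u(I)$ be the number of updates made at $I$. Then
$$|\mathbb E_I((f-P_I)\phi)|\le\delta\quad\text{for every basic }\phi.\tag{5.1}$$
Telescoping the energy over the generations gives
$$\sum_Iu(I)|I|\le\delta^{-2}\|f\|_2^2\le\delta^{-2}\|f\|_1.\tag{5.2}$$

Call $I$ *$\delta$-tame* if $\sum_{J\supset I}u(J)\le\delta^{-3}$. By (5.2), the union of the intervals that are not tame has measure at most $\delta\|f\|_1$.

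For tame $I$, the function $P_I$ involves at most $8\delta^{-11}$ frequencies. On the corresponding torus it has Lipschitz constant at most $16\pi\delta^{-10}$. It is therefore $\delta^{-12}$-structured.

**Lemma 5.1.** *Let $I\in\mathcal D$, let $I'$ be $I$ or one of its halves, and let $b:\mathbb R\to[-1,1]$ be measurable. For every interval $U$ of length $|I|$,*
$$\big|\{z\in U:|\mathbb E_{I'}((f-P_I)b_z)|>8\delta\}\big|\le\delta^5|I|.$$

*Proof.* Write $r=f-P_I$, so that $|r|\le1$. We first show that
$$Z=\{z\in U:|\mathbb E_I(rb_z)|>2\delta\}\quad\text{satisfies}\quad|Z|\le\delta^6|I|.\tag{5.3}$$
Suppose not. Only the values of $b$ on $I+U$ matter, so we may take $b$ to be $2|I|$-periodic. Its Fourier coefficients then satisfy $\sum_n|\hat b(n)|^2\le1$.

Let $\epsilon(z)$ be the sign of $\mathbb E_I(rb_z)$, and put
$$\psi(y)=\frac1{|Z|}\int_Z\epsilon(z)b(y+z)\,dz.$$
Then $|\psi|\le1$ and $\mathbb E_I(r\psi)>2\delta$. The Fourier coefficients of $\psi$ are $\hat b(n)s_n$, where
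$$s_n=\frac1{|Z|}\int_Z\epsilon(z)e\Big(\frac{nz}{2|I|}\Big)dz,\qquad|s_n|\le1,\qquad\sum_n|s_n|^2=\frac{2|I|}{|Z|}<2\delta^{-6}.$$

Keep only the terms with $|s_n|>\delta/2$. There are at most $8\delta^{-8}$ of them. The discarded part has mean square at most $\delta^2/4$ over a period, and hence at most $\delta^2/2$ over $I$. Taking the real part and truncating, we obtain a basic $\phi$ with $\mathbb E_I|\psi-\phi|\le\delta$. Then $\mathbb E_I(r\phi)>\delta$, contradicting (5.1). This proves (5.3), and with it the case $I'=I$.

Now let $I'$ be a half of $I$. Split $U$ into $1/\delta$ intervals of length $\delta|I|$. On one of them, with left endpoint $z_0$, put $\tilde b=b1_{I'+z_0}$. For $z$ in that interval,
$$|\mathbb E_{I'}(rb_z)-2\mathbb E_I(r\tilde b_z)|\le4\delta.$$
Apply (5.3) to $\tilde b$ and sum over the $1/\delta$ intervals. ∎

**Lemma 5.2.** *Let $\mathcal G\subset\mathcal D$ be closed under passing to ancestors. Suppose every $I\in\mathcal G$ is $\delta$-tame and satisfies $\mathbb E_If\le\lambda$. Put $F_I=f$ and $R_I=f-P_I$ for $I\in\mathcal G$, and $F_I=R_I=0$ otherwise. Then*

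(a) *$F$ satisfies $T(2\lambda\log(1/\delta),\,2\delta)$;*

(b) *$R$ satisfies $T(0,\,22\delta)$.*

*Proof.* Fix $J'\subset J$ and $|b|\le1_J$. We may assume $J'\in\mathcal G$, since otherwise both families vanish below $J'$. All integrals in $z$ can be restricted to $|z|\le|J|$.

A *tree with top $H$* is a nonempty collection $\mathcal T\subset\mathcal D$ of subintervals of $H$ that is closed under passing to ancestors inside $H$. Its *terminal partition* consists of the children of members of $\mathcal T$ that are not in $\mathcal T$, together with the members of $\mathcal T$ that are minimal in $\mathcal D$. These intervals partition $H$, and each member of $\mathcal T$ is a union of some of them.

(a) Let $\mathcal P$ be the terminal partition of $\{I\in\mathcal G:I\subset J'\}$. Then $\mathbb E_If\le2\lambda$ for $I\in\mathcal P$. Put
$$G^z=\sum_{I\in\mathcal P}\mathbb E_I(f|b_z|)1_I.$$
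By Fubini's theorem, $\int\|G^z\|_1\,dz\le2\lambda\|b\|_1|J'|$.

The quantity $M_{J',x}b(z)$ is at most $1$, and it is at most the dyadic maximal function of $G^z$ at $x$. Integrating the weak $(1,1)$ inequality over levels between $\delta$ and $1$ gives
$$\int_{J'}M_{J',x}b(z)\,dx\le\delta|J'|+\log(1/\delta)\|G^z\|_1.$$
Integration in $z$ proves (a).

(b) Call $H$ a *root* if $H=J'$, or if $H\subset J'$, $H\in\mathcal G$ and $u(H)>0$. By tameness,
$$\sum_{H\text{ root}}|H|\le2\delta^{-3}|J'|.$$
Let $\mathcal T_H$ consist of those $I\in\mathcal G$ for which $H$ is the smallest root containing $I$. This is a tree with top $H$, and $P_I=P_H$ for $I\in\mathcal T_H$. Let $\mathcal P_H$ be its terminal partition.

For $I\subset H$ put
$$h^H_I(z)=\big(|\mathbb E_I((f-P_H)b_z)|-8\delta\big)_+\le1.$$
Each $I\in\mathcal P_H$ is a member of $\mathcal T_H$ or a half of one. Splitting $[-|J|,|J|]$ into intervals of that member's length and applying Lemma 5.1, we get
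$$\int h^H_I(z)^2\,dz\le2\delta^5|J|\qquad(I\in\mathcal P_H).$$

For $I\in\mathcal T_H$, convexity shows that $h_I^H(z)$ is at most the average over $I$ of $\sum_{I'\in\mathcal P_H}h^H_{I'}(z)1_{I'}$. Doob's $L^2$ inequality, applied for each $z$, therefore gives
$$\int\!\!\int_H\max_{x\in I\in\mathcal T_H}h^H_I(z)^2\,dx\,dz\le8\delta^5|J||H|.$$
Summing over the roots,
$$\int\!\!\int_{J'}\big(M_{J',x}b(z)-8\delta\big)_+^2\,dx\,dz\le16\delta^2|J||J'|.$$
By Cauchy–Schwarz, $\int_{J'}\|M_{J',x}b\|_1\,dx\le(16+\sqrt{32})\,\delta|J||J'|$. This proves (b). ∎

### Proof of Theorem 2.1

Fix an even $m\ge2$. Let $\delta_0$ be the largest power of $2$ not exceeding $c\lambda^{2m}$, where $c=\min(1/8,1/K_*)$. Put
$$\delta_n=\delta_0^{n+1},\qquad K_n=\delta_n^{-13}.$$
Then $K_n\ge\max(K_*,m^2)$ and $\log(1/\delta_0)\lesssim m\log(1/\lambda)$. Let $P^n_I$ be the approximants constructed with parameter $\delta_n$.

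Let $\mathcal G$ consist of the intervals $I$ that are $\delta_n$-tame for all $n$ and satisfy $\mathbb E_Jf\le\lambda$ for all $J\supset I$. The intervals outside $\mathcal G$ are covered by two sets:

* the union of the $J\in\mathcal D$ with $\mathbb E_Jf>\lambda$, which does not depend on $m$ and has measure at most $\|f\|_1/\lambda$;
* a set of measure at most $\sum_n\delta_n\|f\|_1\le2\delta_0\|f\|_1$.

Discard both sets. For $I\in\mathcal G$, define
$$Q^0_I=P^0_I,\qquad Q^n_I=P^n_I-P^{n-1}_I\quad(n\ge1),$$
and put $Q_I^n=0$ for $I\notin\mathcal G$.

Each $Q_I^n$ is $2\delta_n^{-12}$-structured, and each point lies in at most $2\delta_n^{-3}+2$ change intervals of $Q^n$. So $Q^n$ has complexity at most $K_n$. By Lemma 5.2 and the triangle inequality:

* $Q^0$ is nonnegative and satisfies $T(\alpha_0,\eta_0)$, with $\alpha_0=2\lambda\log(1/\delta_0)$ and $\eta_0=24\delta_0$;
* for $n\ge1$, $Q^n$ satisfies $T(0,\eta_n)$, with $\eta_n=44\delta_0^n$.

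In each case $\eta_n\ge1/K_n$, so Proposition 2.2 applies. By (5.2), the set $\Omega$ belonging to $Q^n$ has measure at most $2\delta_n^{-2}\|f\|_1$. The resulting exceptional sets thus have total measure $O(\delta_0\|f\|_1)$. Discard them too.

We have $\eta_n\log K_n\lesssim\delta_0^{\max(n,1)/2}$, and hence $(\eta_n\log K_n)^{1/m}\lesssim\lambda^{\max(n,1)}$. For every remaining $x$, therefore,
$$\sum_{n\ge0}\|Q^n\|_{x,m}\lesssim m^2\lambda\log^2(1/\delta_0)+m\lambda\lesssim m^4\lambda\log^2(1/\lambda).$$

All sines and cosines are basic functions, and trigonometric polynomials are dense in $L^1(I)$. So (5.1) and the bound $|f-P_I^n|\le1$ imply that $P^n_I\to f$ weak-$*$ in $L^\infty(I)$. Thus
$$\mathbb E_I(fg_z)=\sum_{n\ge0}Q^n_I[g](z)$$
for every $I\in\mathcal G$, every locally integrable $g$ and every $z$. All intervals containing a remaining point $x$ belong to $\mathcal G$. Hence $\|f\|_{x,m}\le\sum_n\|Q^n\|_{x,m}$.

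Finally, the discarded sets that depend on $m$ have measure $O(\lambda^{2m}\|f\|_1)$. This is summable over $m$, which completes the proof. ∎

## 6. Proofs of Theorems A and B

For a measurable function $f$ on $X$, let $\mathcal Rf(x)\in[0,\infty]$ be the least constant such that
$$\sum_{i\in E}\sup_N\frac1N\sum_{n=1}^N|f(\tau^nx)|\,|g(i+n)|\le\mathcal Rf(x)\,m^4(\#E)^{1/m}\|g\|_{\ell^{m'}}$$
for all even $m\ge2$, all finite $E\subset\mathbb Z$ and all finitely supported $g$ on $\mathbb Z$.

It suffices to consider rational-valued $g$, so $\mathcal Rf$ is measurable. The operator $\mathcal R$ is homogeneous and countably subadditive. By the Hardy–Littlewood inequality, $\mathcal Rf\le C_2\sup|f|$ for an absolute constant $C_2$.

The definition implies a weak type $(m',m')$ inequality on $\mathbb Z$. Calderón's transference principle then gives, for every system $Y$ and every $x$ with $\mathcal Rf(x)<\infty$,
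$$\nu\{y:A^*(f,g)(x,y)>t\}\le\Big(\frac{m^4\,\mathcal Rf(x)}t\Big)^{m'}\|g\|_{L^{m'}(Y)}^{m'}.\tag{6.1}$$

**Proposition 6.1.** *If $|f|\le H$ and $t>0$, then*
$$\mu\{\mathcal Rf>t\}\lesssim t^{-1}\log^2(e+H/t)\,\|f\|_1.\tag{6.2}$$

*Proof.* We may assume $H=1$ and $f\ge0$. It suffices to show that, for $0<\lambda\le1/2$,
$$\mu\{\mathcal Rf>C\lambda\log^2(1/\lambda)\}\lesssim\|f\|_1/\lambda.\tag{6.3}$$
Indeed, for $t\le1$ we then take $\lambda=ct/\log^2(e+1/t)$ with a small absolute constant $c$. The case $t>1$ follows from the case $t=1$ and the bound $\mathcal Rf\le C_2$.

Fix $N_0$, and define $\mathcal R_{N_0}$ in the same way as $\mathcal R$ but with $N\le N_0$. For $x_0\in X$, put $F(y)=f(\tau^{\lfloor y\rfloor}x_0)$ on $[0,2N_0)$ and $F=0$ elsewhere.

By the one-third trick, every bounded interval is contained in an interval at most six times as long from one of the two dyadic grids
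$$\{2^k([0,1)+n+(-1)^k\omega):k,n\in\mathbb Z\},\qquad\omega\in\{0,1/3\}.$$
In each grid, use the scales from $1$ up to a fixed power of $2$ exceeding $12N_0$. Apply Theorem 2.1 to the restriction of $F$ to each top interval. The exceptional sets have total measure $O(\|F\|_1/\lambda)$.

Suppose that $0\le j<N_0$ and that $[j,j+1)$ contains a nonexceptional point $x$. Given $g$ on $\mathbb Z$, put $G(y)=|g(\lfloor y\rfloor)|+|g(\lfloor y\rfloor-1)|$, so that $\|G\|_{m'}\le2\|g\|_{\ell^{m'}}$.

For $N\le N_0$, choose a grid interval $I\supset[j,j+N+1)$ with $|I|\le12N$. It contains $x$. For every $z\in[i-j,i-j+1)$,
$$\frac1N\sum_{n=1}^Nf(\tau^{j+n}x_0)|g(i+n)|\le12\,\mathbb E_I(FG_z).$$
Take the maximum over $N\le N_0$, and integrate over the union of these $z$-intervals for $i\in E$. Theorem 2.1 gives $\mathcal R_{N_0}f(\tau^jx_0)\le C\lambda\log^2(1/\lambda)$. Consequently
$$\#\{0\le j<N_0:\mathcal R_{N_0}f(\tau^jx_0)>C\lambda\log^2(1/\lambda)\}\lesssim\frac1\lambda\sum_{n=0}^{2N_0-1}f(\tau^nx_0).$$
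Integrate in $x_0$, divide by $N_0$, and let $N_0\to\infty$. Since $\mathcal R_{N_0}f$ increases to $\mathcal Rf$, this proves (6.3). ∎

### Proof of Theorem B

Let $r>1$ and $t>0$, and put $t'=t/(2C_2)$. For $j\ge1$, let $f_j$ be the part of $f$ where $2^{j-1}t'<|f|\le2^jt'$. The part where $|f|\le t'$ contributes at most $t/2$ to $\mathcal Rf$. So (6.2) gives
$$\mu\{\mathcal Rf>t\}\le\sum_{j\ge1}\mu\Big\{\mathcal Rf_j>\frac t{4j^2}\Big\}\lesssim\frac1t\sum_{j\ge1}j^4\|f_j\|_1\lesssim_rt^{-r}\|f\|_r^r.$$
By Marcinkiewicz interpolation, $\mathcal R$ is bounded on $L^p(X)$ for $1<p\le\infty$.

Choose an even $m$ with $m'<q$. For fixed $x$, the operator $g\mapsto A^*(f,g)(x,\cdot)$ satisfies (6.1). Its norm on $L^\infty(Y)$ is at most $f^*(x)=\sup_NN^{-1}\sum_{n=1}^N|f(\tau^nx)|$. By interpolation, its norm on $L^q(Y)$ is at most
$$C_f(x):=C_q\big(\mathcal Rf(x)+f^*(x)\big).$$
The $L^p$ bound for $\mathcal R$ and the maximal ergodic theorem give $\|C_f\|_p\lesssim_{p,q}\|f\|_p$. ∎

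### Proof of Theorem A

Write $f=\sum_{j\ge0}f_j$. Here $f_0$ is the part of $f$ where $|f|\le2$, and for $j\ge1$, $f_j$ is the part where $2^{2^{j-1}}<|f|\le2^{2^j}$. The hypothesis gives $\sum_j2^{(2+\varepsilon)j}\|f_j\|_1<\infty$. By (6.2),
$$\sum_{j\ge1}\mu\{\mathcal Rf_j>j^{-2}\}\lesssim\sum_{j\ge1}j^24^j\|f_j\|_1<\infty.$$
By the Borel–Cantelli lemma, $\mathcal Rf(x)\le\sum_j\mathcal Rf_j(x)<\infty$ for almost every $x$. Let $X_0$ be the set of such $x$ that also lie in the full measure set given by Bourgain's theorem for each bounded function $f_j$.

Fix $x\in X_0$, a system $Y$, and $g\in L(\log L)^{4+\varepsilon}(Y)$. Decompose $g=\sum_jg_j$ in the same way. For $j\ge1$ take $m=2^j$. Since $m'-1\le2/m$, we have
$$\|g_j\|_{m'}^{m'}\le4\|g_j\|_1,\qquad(j^2m^4)^{m'}\lesssim j^2m^4.$$
Thus (6.1) gives
$$\nu\{y:A^*(f,g_j)(x,y)>j^{-2}\}\lesssim(1+\mathcal Rf(x))^2\,j^22^{4j}\|g_j\|_1.$$
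This is summable in $j$. Hence $\sum_jA^*(f,g_j)(x,y)<\infty$ for almost every $y$, the term $j=0$ being finite by (6.1). For such $y$, the series $A_N(f,g)=\sum_jA_N(f,g_j)$ converges uniformly in $N$. It therefore suffices to prove convergence of $A_N(f,g_j)$ for each $j$.

By (6.1) with $m=2$, and because $\nu(Y)=1$,
$$\|A^*(f_i,g_j)(x,\cdot)\|_{L^1(Y)}\lesssim\mathcal Rf_i(x)\|g_j\|_2.$$
This is summable in $i$. So, for almost every $y$, the series $A_N(f,g_j)=\sum_iA_N(f_i,g_j)$ also converges uniformly in $N$. Each term converges almost everywhere as $N\to\infty$, by Bourgain's theorem. ∎

## 7. Proof of Theorem C

We use the classical fact that the phases of a lacunary sequence can be prescribed almost freely. The same kind of independence underlies Kolmogorov's divergent Fourier series and sweeping-out constructions in ergodic theory.

Let $X=Y=\mathbb Z_2$ be the group of 2-adic integers, with Haar measure and the map $x\mapsto x+1$.

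**Lemma 7.1.** *Let $K\ge2$ be a power of $2$. There is $f_K\ge0$ with $\int f_K=1$ and the following property. For every $x$ there is an indicator function $g_{K,x}$ with $\int g_{K,x}=2/K$ such that, for every $y$,*
$$A_N(f_K,g_{K,x})(x,y)\ge\tfrac12\quad\text{for some }N\ge K.$$

*Proof.* Put $n=2^K$ and $D=K^n$. For $i\in\mathbb Z$, let $\bar i\in\{0,\dots,n-1\}$ be its residue modulo $n$, and put
$$p_i=iD+K^{\bar i}\in(iD,(i+1)D).$$
The set $\Lambda=\{p_i:i\in\mathbb Z\}$ has density $1/D$ and period $nD$, which is a power of $2$. So $f_K=D1_\Lambda$ defines a function on $\mathbb Z_2$ with integral $1$.

Fix $x$. Let $\tilde x\in[0,nD)$ be its residue modulo $nD$, and put $i_0=\lfloor\tilde x/D\rfloor$. Consider the blocks
$$V_k=\{i_0+v:2^k\le v<2^{k+1}\},\qquad0\le k<K.$$
All the elements of these blocks are distinct modulo $n$. We can therefore choose digits $d_0,\dots,d_{n-1}\in\{0,\dots,K-1\}$ with $d_{\bar i}=k$ whenever $i\in V_k$. Put $\theta=\sum_{r=0}^{n-1}d_rK^{-r-1}$. Then $D\theta\in\mathbb Z$, and
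$$p_i\theta\in[k/K,(k+1)/K)\pmod1\qquad(i\in V_k).\tag{7.1}$$

Since $D$ is a power of $2$, the point $y\theta\bmod1$ is well defined for $y\in\mathbb Z_2$. Let $g_{K,x}$ be the indicator of the set where $y\theta\in[0,2/K)\pmod1$.

The point $y\theta$ is uniformly distributed on the subgroup generated by $\theta$. The order of this subgroup is a power of $2$, and by (7.1) it is at least $K$. It is thus a multiple of $K$, and so $\int g_{K,x}=2/K$.

Given $y$, choose $0\le k<K$ with $(y-\tilde x)\theta+k/K\in[0,1/K)\pmod1$. Put $N=2^{k+1}D$. For each of the $2^k$ indices $i\in V_k$, the integer $\ell=p_i-\tilde x$ lies in $[1,N]$. It satisfies $f_K(x+\ell)=D$ and, by (7.1), $g_{K,x}(y+\ell)=1$. Hence
$$A_N(f_K,g_{K,x})(x,y)\ge2^kD/N=\tfrac12.\qquad∎$$

To prove Theorem C, put
$$f=\sum_{j\ge1}j^{-2}f_{2^j},\qquad g_x=\sum_{j\ge1}j^3g_{2^j,x}.$$
Then $f\in L^1$, and $\|g_x\|_q\le\sum_jj^32^{(1-j)/q}<\infty$ for every $1\le q<\infty$. By positivity and Lemma 7.1, for all $x$, $y$ and $j$ there is $N\ge2^j$ with $A_N(f,g_x)(x,y)\ge j/2$. Therefore $\limsup_NA_N(f,g_x)(x,y)=\infty$. ∎
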